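\documentclass[11pt,a4paper,reqno]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,tikz-cd}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fY}{\mathfrak Y}
\newcommand{\Mot}{\mathsf M}
\newcommand{\Gr}{\mathsf G}
\newcommand{\Se}{\mathsf S}
\newcommand{\kk}{\mathbf k}
\newcommand{\id}{\mathrm{id}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\disc}{disc}
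\DeclareMathOperator{\Ku}{Ku}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\title{A motivic Jordan--H\"older theorem for semiorthogonal decompositions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that noncommutative motives govern the failure of the Jordan--H\"older property. A smooth and proper dg category is a semiorthogonal factor of a gluing of given categories if and only if its motive is a summand of a sum of their motives. As a result, uniqueness fails even for factors which are derived categories of elliptic curves or Kuznetsov components of cubic threefolds. We also determine what all semiorthogonal decompositions of a category have in common. Up to phantoms and $2$-torsion, it is the class of the motive together with the determinant of the Serre functor.
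\end{abstract}

\tableofcontents

\setlength\parindent{0pt}
\setlength{\parskip}{5pt}

\section{Introduction}

\subsection*{The Jordan--H\"older problem for SODs}

Two semiorthogonal decompositions (SODs) of one category into indecomposable pieces can have different factors. Bondal found an example among quivers with relations. Examples of the form $D^b(X)$ were given by B\"ohning--Graf von Bothmer--Sosna \cite{BGS} and Kuznetsov \cite{Kuz13}. Krah \cite{Krah} showed that a category with a full exceptional collection can contain a phantom, and further examples appear in \cite{MXY,LS}. Halpern-Leistner \cite{HL} proposed to admit only \emph{polarizable} SODs, in which every factor carries a stability condition. Haiden and Wu \cite{HW} proved that uniqueness fails for these as well.

In each of these examples the offending factor is not the derived category of a variety, and it carries no interesting Hodge structure. They therefore leave open the form of uniqueness which birational geometry asks for. If $X$ is a rational $n$-fold, then $D^b(X)$ is a factor of a category glued from derived categories of varieties of dimension at most $n-2$. Kuznetsov's approach to irrationality \cite{Kuz16} would follow if certain special categories, such as the Kuznetsov component of a cubic, could not occur in such a gluing without occurring in one of the pieces. This leads to two questions.
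\begin{enumerate}
\item[(A)] Which categories are factors of a category glued from copies of given ones?
\item[(B)] Which quantities, summed over the factors, do not depend on the SOD?
\end{enumerate}
We answer (A) completely, and (B) for quantities which vanish on phantoms. We work over $\mathbb C$.

\subsection*{Which factors can occur}

Let $\Mot$ be the additive category with an object $U(\cA)$ for each smooth and proper dg category $\cA$, and with
\[
\Hom(U(\cA),U(\cB))=K_0(\Fun(\cA,\cB)).
\]
Its idempotent completion is Kontsevich's category of noncommutative Chow motives \cite{Tab15}, with integer coefficients. We write $U(X)$ for $U(D^b(X))$. A smooth projective variety $V$ is \emph{built from} a set $\fY$ of varieties if $D^b(V)$ has an SOD consisting of exceptional objects and categories $D^b(Y)$ with $Y\in\fY$. Such an SOD is polarizable by a theorem of Li \cite{Li}.

\begin{theorem}[Theorem~\ref{thm:factors}]\label{intro:factors}
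Let $\fY$ be a nonempty set of smooth projective varieties and $\cA$ a smooth and proper dg category. The following are equivalent:
\begin{enumerate}
\item $U(\cA)$ is a direct summand of a finite sum of motives $U(Y)$ with $Y\in\fY$.
\item $\cA$ is a factor of a smooth and proper category $\langle D^b(Y_1),\dots,D^b(Y_r)\rangle$ with all $Y_i\in\fY$.
\item $\cA$ is a factor of $D^b(V)$ for a smooth projective rational variety $V$ built from $\fY$.
\end{enumerate}
\end{theorem}

Taking for $\fY$ all varieties, we see that the motive of $\cA$ decides whether $\cA$ is geometric in the sense of Orlov \cite{Orl16}. Smaller sets $\fY$ give failures of uniqueness of a new kind.

\begin{corollary}\label{intro:curves}
Let $C,C'$ be smooth projective curves. Then $D^b(C')$ is a factor of the derived category of a variety built from $C$ if and only if the Jacobian $J(C')$ is a direct factor of a power of $J(C)$, polarizations being ignored.

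In particular, there are elliptic curves $E,E'$ with $D^b(E)\not\simeq D^b(E')$ and a rational variety $V$ built from $E$ such that $D^b(E')$ is a factor of $D^b(V)$.
\end{corollary}

Here the given factors and the unexpected one are all geometric, Calabi--Yau, polarizable and indecomposable \cite{Okawa}. The same phenomenon reaches the categories which motivated the problem.

\begin{corollary}\label{intro:cubics}
Let $X$ be a smooth projective variety of dimension $n\ge2$.
\begin{enumerate}
\item If $\mathrm{CH}_0(X)$ is universally trivial, then $D^b(X)$ is a factor of $D^b(V)$ for a rational variety $V$ built from varieties of dimension at most $n-2$.
\item The Kuznetsov component $\Ku(X)$ of a cubic threefold is a factor of the derived category of a variety built from curves if and only if $\mathrm{CH}_0(X)$ is universally trivial.
\item If $X$ is a special cubic fourfold of discriminant not divisible by $4$, then $\Ku(X)$ is a factor of the derived category of a variety built from surfaces.
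\end{enumerate}
\end{corollary}

Cubic threefolds satisfying the condition in (2) exist by Voisin \cite{Voi}. Their Kuznetsov components are not factors of any single curve, since the Serre functor satisfies $\Se^3\cong[5]$. Part (3) applies to a very general cubic of discriminant $30$, for which $\Ku(X)$ is not the derived category of a surface \cite{Has,AT}.

\subsection*{What all decompositions have in common}

We call a smooth and proper category $\cP$ a \emph{phantom} if $U(\cP)=0$. Let $\Gr$ be the abelian group generated by equivalence classes of smooth and proper categories, with relations
\[
[\cC]=[\cA]+[\cB]\ \text{ if }\cC=\langle\cA,\cB\rangle,
\qquad [\cP]=0\ \text{ if $\cP$ is a phantom}.
\]
Without the second relation this is the Grothendieck group of Bondal--Larsen--Lunts \cite{BLL}, formed from all smooth and proper categories. Homomorphisms out of $\Gr$ are exactly the quantities in (B) which vanish on phantoms. One such homomorphism is the class of the motive in $K_0(\Mot)$; see \cite{Tab16}. Another is the class of the Serre functor $\Se_\cA$, viewed as an automorphism of $U(\cA)$, in Bass's group $K_1(\Mot)$.

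\begin{theorem}[Theorem~\ref{thm:JH}]\label{intro:JH}
The kernel of
\[
\Gr\longrightarrow K_0(\Mot)\oplus K_1(\Mot),\qquad
[\cA]\longmapsto\bigl([U(\cA)],[\Se_\cA]\bigr),
\]
is annihilated by $2$. More precisely, $[\cA]=[\cB]$ in $\Gr$ if and only if $U(\cA)$ and $U(\cB)$ are stably isomorphic by an isomorphism of trivial discriminant.
\end{theorem}

The discriminant compares the two Euler forms in $K_1(\Mot)$; see Definition~\ref{def:disc}. For the curves of Corollary~\ref{intro:curves} we get $4[D^b(E)]=4[D^b(E')]$. Thus no integer-valued quantity as in (B) which vanishes on phantoms can tell these two factors apart.

\subsection*{From motives to embeddings}

Both theorems come from the following statement. For a morphism of motives $f=[F]$, let $f^\dagger$ be the class of the right adjoint of $F$.

\begin{theorem}[Theorem~\ref{thm:embedding}]\label{intro:embedding}
Let $\fS$ be a set of smooth and proper categories, not all zero, and let $f\colon U(\cA)\to U(\cB)$. Then $f$ lifts to a fully faithful functor from $\cA$ to a smooth and proper category $\langle\cB,\cS_1,\dots,\cS_r\rangle$ with all $\cS_i\in\fS$ if and only if $f^\dagger f-1$ factors through a sum of motives of members of $\fS$.
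\end{theorem}

The closest earlier result is due to Efimov \cite{Efi}. Using a Wall finiteness obstruction for dg algebras, he showed that a smooth and proper category embeds into one with a full exceptional collection when the class of its diagonal is a sum of external products. This is the case $\cB=0$, $\fS=\{D^b(\mathrm{pt})\}$. From his work we take the idea of applying Thomason's theorem on dense subcategories to bimodules. Our proof then proceeds by two elementary gluing moves. They allow arbitrary $\fS$ and add no further copies of $\cB$, and Theorem~\ref{intro:JH} needs both features. The passage to varieties is a variant of Orlov's geometric realizations \cite{Orl16} which keeps track of the factors. Our treatment of discriminants is modelled on the stabilization of Seifert forms by Hopf plumbing; compare \cite{NR}.

Our results have three limitations. The variety $V$ has large dimension, so nothing follows about the rationality of a given cubic. We do not show that the complement of $\cA$ in $D^b(V)$ is polarizable or decomposes into varieties. Finally, we do not determine the classes of phantoms.

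\begin{question}
Does every phantom have class zero in the Bondal--Larsen--Lunts group?
\end{question}

\subsection{Contents}

Section~\ref{sec:pre} fixes conventions on gluing and motives, and records the consequence of Thomason's theorem that we need. Section~\ref{sec:moves} introduces the two moves, proves Theorem~\ref{intro:embedding}, and realizes gluings with exceptional objects inside blow-ups. Section~\ref{sec:main} contains the proofs of Theorems~\ref{intro:factors} and~\ref{intro:JH} and of the corollaries.

\section{Preliminaries}\label{sec:pre}

From now on a \emph{category} is an idempotent complete pre-triangulated dg category which is smooth and proper, and a \emph{functor} is a quasi-functor. We regard categories as stable $\infty$-categories, so fibres, pullbacks and commutative diagrams are meant in the homotopy coherent sense. Varieties are smooth, projective and connected, and all functors between their derived categories are derived. We write $\kk=D^b(\mathrm{pt})$.

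\subsection{Adjoints and gluing}

We use the following standard facts \cite{TV,KL,Orl16}. The category $\Fun(\cA,\cB)$ is equivalent to the category of perfect $\cA^{\mathrm{op}}\otimes\cB$-modules. It is therefore generated, under shifts, cones and summands, by the functors $\Hom(a,-)\otimes b$. Every functor $F$ has a left adjoint and a right adjoint $F^!$. The assignment $F\mapsto F^!$ is an exact anti-equivalence $\Fun(\cA,\cB)\to\Fun(\cB,\cA)$, and
\begin{equation}\label{eq:serre}
F^{!!}\cong\Se_\cB F\Se_\cA^{-1}.
\end{equation}
We call $\cA$ a \emph{factor} of $\cC$ if there is a fully faithful functor $\cA\to\cC$. Its image is then admissible, and both orthogonals are smooth and proper.

For a functor $N\colon\cB\to\cS$, the \emph{gluing} $\cC=\cB\rtimes_N\cS$ is the category of triples $(b,s,\varphi)$ with $b\in\cB$, $s\in\cS$ and $\varphi\colon s\to Nb$. Its morphism complexes are
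\begin{equation}\label{eq:hom}
\Hom\bigl((b,s,\varphi),(b',s',\varphi')\bigr)
=\Hom(b,b')\times_{\Hom(s,Nb')}\Hom(s,s').
\end{equation}
It is smooth and proper. The embeddings $\iota(b)=(b,Nb,\id)$ and $j(s)=(0,s,0)$ give an SOD $\cC=\langle\cB,\cS\rangle$, with $j^!\iota=0$ and $\iota^!j\cong N^!$. The projection $p(b,s,\varphi)=b$ is left adjoint to $\iota$. Conversely, a category with an SOD $\langle\cB,\cS\rangle$ is the gluing along the left adjoint of $\iota^!j$; see \cite[Section 4]{KL}.

Functors $F\colon\cA\to\cB$ and $G\colon\cA\to\cS$, together with a morphism $\xi\colon G\to NF$, define a functor $\wt F=(F,G,\xi)\colon\cA\to\cC$ with $p\wt F=F$. Morphisms $\xi\colon G\to NF$ correspond by adjunction to morphisms $\alpha\colon F^!\to G^!N$, and we call $\xi$ and $\alpha$ \emph{mates}. By \eqref{eq:hom},
\begin{equation}\label{eq:adjoint}
\wt F^!(b,s,\varphi)=F^!b\times_{G^!Nb}G^!s,
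\end{equation}
where the pullback is formed with $\alpha_b$ and $G^!\varphi$.

\subsection{Noncommutative motives}

Direct sums in $\Mot$ are given by products of categories. Every morphism in $\Mot$ is the class of a functor. The operation $[F]^\dagger=[F^!]$ is additive and bijective, and it reverses composition. It need not be an involution.

If $\cC=\langle\cB,\cS\rangle$, the triangle of projection functors shows that
\begin{equation}\label{eq:additive}
g=([\iota],[j])\colon U(\cB)\oplus U(\cS)\longrightarrow U(\cC)
\quad\text{is invertible, and}\quad
g^\dagger g=\begin{pmatrix}1&[\iota^!j]\\0&1\end{pmatrix}.
\end{equation}
For every variety $Y$, the choice of a point makes $U(\kk)$ a summand of $U(Y)$.

There exist nonzero categories with zero motive, by Gorchinskiy--Orlov \cite{GO} and Krah \cite{Krah}. We fix one and denote it by $\cK$.

\subsection{Functors of finite length}

Let $\fS$ be a set of categories, not all zero.

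\begin{definition}
A \emph{cell} is a functor which factors through a member of $\fS$. The zero functor has \emph{length} $0$. A functor $T$ has length at most $n$ if there is an exact triangle $T'\to T\to T''$ in which $T'$ has length at most $n-1$ and $T''$ is a cell.
\end{definition}

Since every functor is a right adjoint, a cell $\cB\to\cA$ can be written as $G^!H$ with $G\colon\cA\to\cS$, $H\colon\cB\to\cS$ and $\cS\in\fS$. The classes of cells generate a two-sided ideal $I_\fS$ of $\Mot$. It consists of the morphisms which factor through a finite sum of motives of members of $\fS$. We write $\equiv$ for congruence modulo $I_\fS$.

\begin{lemma}\label{lem:thomason}
A functor $T\colon\cB\to\cA$ has finite length if and only if $[T]\equiv0$.
\end{lemma}

\begin{proof}
By the octahedral axiom, the functors of finite length form a strictly full triangulated subcategory of the homotopy category of $\Fun(\cB,\cA)$. Choose $\cS\in\fS$ and a nonzero object $s\in\cS$. For $b\in\cB$ and $a\in\cA$, the composite of $\Hom(b,-)\otimes s$ and $\Hom(s,-)\otimes a$ is a cell, and it has $\Hom(b,-)\otimes a$ as a summand. Hence every functor is a summand of a functor of finite length.

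Thomason's theorem \cite[Theorem 2.1]{Tho} says that an object belongs to such a dense subcategory if and only if its class lies in the subgroup of $K_0$ generated by the subcategory. Here that subgroup is $I_\fS$.
\end{proof}

\section{Gluing constructions}\label{sec:moves}

We keep the set $\fS$. In this section we prove the following theorem, and then show how to realize gluings with $\kk$ geometrically.

\begin{theorem}\label{thm:embedding}
For $f\colon U(\cA)\to U(\cB)$ the following are equivalent:
\begin{enumerate}
\item $f^\dagger f\equiv1$.
\item There are a category $\cC=\langle\cB,\cS_1,\dots,\cS_r\rangle$ with all $\cS_i\in\fS$ and a fully faithful functor $\wt F\colon\cA\to\cC$ with $[p\wt F]=f$. Here $p$ is left adjoint to the inclusion of $\cB$.
\end{enumerate}
\end{theorem}

\subsection{Two moves}

We start from any functor $F$ of class $f$. Repeating the first move gives $F$ a left inverse $R$. Repeating the second turns $R$ into the right adjoint of $F$. Each move glues on one member of $\fS$ and removes one cell from an error term.

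\begin{lemma}\label{lem:first}
Let $F\colon\cA\to\cB$ and $R\colon\cB\to\cA$ satisfy $[R]\equiv[F^!]$. Let $u\colon\id\to RF$ be a morphism whose cone has length at most $n$, where $n\ge1$. Then there are a gluing $\cC=\cB\rtimes_N\cS$ with $\cS\in\fS$, functors $\wt F\colon\cA\to\cC$ and $\wt R\colon\cC\to\cA$, and a morphism $\wt u\colon\id\to\wt R\wt F$, such that $p\wt F=F$, $[\wt R]\equiv[\wt F^!]$, and the cone of $\wt u$ has length at most $n-1$.
\end{lemma}

\begin{proof}
Let $Q$ be the cone of $u$. Choose a triangle $Q'\to Q\to G^!H$, where $G,H\colon\cA\to\cS$ with $\cS\in\fS$, and $Q'$ has length at most $n-1$. Let $\theta$ be the composite $RF\to Q\to G^!H$, and let $\theta^\flat\colon GRF\to H$ be its adjunct. Put
\[
N=GR,\qquad L=\fib(\theta^\flat),
\]
and let $\xi\colon L\to NF$ be the natural morphism. For $\cC=\cB\rtimes_N\cS$ define
\[
\wt F=(F,L,\xi),\qquad
\wt R(b,s,\varphi)=Rb\times_{G^!GRb}G^!s,
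\]
where $Rb\to G^!GRb$ is the unit. Since $G^!L$ is the fibre of $G^!\theta^\flat$, we have
\[
\wt R\wt F=RF\times_{G^!GRF}G^!L\cong\fib\bigl(RF\to G^!GRF\to G^!H\bigr)=\fib(\theta).
\]
The octahedral axiom for $RF\to Q\to G^!H$ now gives a triangle $\id\to\wt R\wt F\to Q'$. Finally, the definition of $\wt R$ and formula \eqref{eq:adjoint} give $[\wt R]\equiv[Rp]\equiv[F^!p]\equiv[\wt F^!]$.
\end{proof}

By a \emph{retraction} of $F\colon\cA\to\cB$ we mean a functor $R\colon\cB\to\cA$ with a morphism $\kappa\colon F^!\to R$ such that the composite
\[
\id\xrightarrow{\ \eta\ }F^!F\xrightarrow{\ \kappa F\ }RF
\]
is invertible, where $\eta$ is the unit.

\begin{lemma}\label{lem:second}
Let $(R,\kappa)$ be a retraction of $F$ such that the cone of $\kappa$ has length at most $n$, where $n\ge1$. Then there are a gluing $\cC=\cB\rtimes_N\cS$ with $\cS\in\fS$, a functor $\wt F\colon\cA\to\cC$ with $p\wt F=F$, and a retraction $(\wt R,\wt\kappa)$ of $\wt F$ such that the cone of $\wt\kappa$ has length at most $n-1$.
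\end{lemma}

\begin{proof}
Let $T$ be the cone of $\kappa$. Choose a triangle $T'\to T\xrightarrow{\tau}G^!H$, where $G\colon\cA\to\cS$ and $H\colon\cB\to\cS$ with $\cS\in\fS$, and $T'$ has length at most $n-1$. Let $\nu\colon GR\to H$ be the adjunct of the composite $R\to T\to G^!H$, and let $\varepsilon\colon N\to GR$ be the fibre of $\nu$.

In the following diagram the right square commutes by the definition of $\nu$. We define $\alpha$ and the left square by taking fibres.
\begin{equation}\label{eq:ladder}
\begin{tikzcd}
F^!\arrow[r,"\kappa"]\arrow[d,"\alpha"']&R\arrow[r]\arrow[d,"\mathrm{unit}"]&T\arrow[d,"\tau"]\\
G^!N\arrow[r,"G^!\varepsilon"']&G^!GR\arrow[r,"G^!\nu"']&G^!H
\end{tikzcd}
\end{equation}
Let $\alpha^\flat\colon GF^!\to N$ be the adjunct of $\alpha$. The mate of $\alpha$ is $\xi=\alpha^\flat F\circ G\eta\colon G\to NF$. For $\cC=\cB\rtimes_N\cS$ define
\[
\wt F=(F,G,\xi),\qquad
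\wt R(b,s,\varphi)=Rb\times_{G^!GRb}G^!s,
\]
where $G^!s\to G^!GRb$ is $G^!(\varepsilon_b\varphi)$. By \eqref{eq:adjoint}, the left square of \eqref{eq:ladder} and the identity of $G^!s$ induce a morphism
\[
\wt\kappa\colon\ \wt F^!(b,s,\varphi)=F^!b\times_{G^!Nb}G^!s
\longrightarrow Rb\times_{G^!GRb}G^!s=\wt R(b,s,\varphi).
\]
Cones commute with pullbacks. The cone of $\wt\kappa$ is therefore the functor
\[
(b,s,\varphi)\longmapsto Tb\times_{G^!Hb}0=\fib(\tau_b).
\]
This is $T'p$, which has length at most $n-1$.

It remains to check that $(\wt R,\wt\kappa)$ is a retraction. The left square of \eqref{eq:ladder} says that $\varepsilon\circ\alpha^\flat=G\kappa$. Hence
\[
\varepsilon F\circ\xi=G(\kappa F\circ\eta)\colon G\to GRF
\]
is invertible, and so is the projection $\wt R\wt F=RF\times_{G^!GRF}G^!G\to RF$. By \eqref{eq:hom}, the projection $\wt F^!\wt F\to F^!F$ carries the unit of $\wt F$ to $\eta$. Thus the composite $\id\to\wt F^!\wt F\to\wt R\wt F\to RF$ is the isomorphism $\kappa F\circ\eta$. It follows that $\id\to\wt R\wt F$ is invertible.
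\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:embedding}]
Assume (2), and let $\iota=p^!$ be the inclusion of $\cB$. The fibre of $\id_\cC\to\iota p$ has finite length. Hence $f^\dagger f=[\wt F^!\iota p\wt F]\equiv[\wt F^!\wt F]=1$.

Assume (1), and choose $F$ of class $f$. The cone of the unit $\id\to F^!F$ has finite length by Lemma~\ref{lem:thomason}. Starting with $R=F^!$, we apply Lemma~\ref{lem:first} until the cone vanishes. We obtain a category $\cB_1=\langle\cB,\cS_1,\dots,\cS_m\rangle$, a lift $F_1\colon\cA\to\cB_1$ of $F$, a functor $R_1$ with $[R_1]\equiv[F_1^!]$, and an isomorphism $u\colon\id\to R_1F_1$.

Let $\kappa$ be the composite $F_1^!\to R_1F_1F_1^!\to R_1$ of $uF_1^!$ and the counit. The triangle identity gives $\kappa F_1\circ\eta=u$, so $(R_1,\kappa)$ is a retraction. Since $[R_1]\equiv[F_1^!]$, the cone of $\kappa$ has finite length, again by Lemma~\ref{lem:thomason}.

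We now apply Lemma~\ref{lem:second} until this cone vanishes. The result is a lift $\wt F$ of $F$ with a retraction $(\wt R,\wt\kappa)$ in which $\wt\kappa$ is invertible. The unit of $\wt F$ is then invertible, so $\wt F$ is fully faithful.
\end{proof}

For $\fS=\{\cK\}$ the ideal $I_\fS$ is zero, and we get the following.

\begin{corollary}\label{cor:isometry}
Let $f\colon U(\cA)\to U(\cB)$ satisfy $f^\dagger f=1$. Then there are a category $\cC=\langle\cB,\cP\rangle$ with $U(\cP)=0$ and a fully faithful functor $\wt F\colon\cA\to\cC$ with $[p\wt F]=f$. If $f$ is invertible, then $\cC=\langle\cP',\cA\rangle$ with $U(\cP')=0$, and so $[\cA]=[\cB]$ in $\Gr$.
\end{corollary}

\begin{proof}
The first claim is Theorem~\ref{thm:embedding}. By \eqref{eq:additive}, the class $[p]$ is invertible. If $f$ is invertible then so is $[\wt F]$, and \eqref{eq:additive} shows that the orthogonal of $\cA$ has zero motive.
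\end{proof}

\subsection{Realization by blow-ups}

The next lemma is a global version of an observation of Eisenbud and Schreyer \cite{ES}.

\begin{lemma}\label{lem:bundle}
Let $W$ be a variety and $y\in D^b(W)$. For some $m$ there is a nonzero vector bundle $\cV$ on $W\times\mathbb P^m$ whose direct image under $\pi\colon W\times\mathbb P^m\to W$ is a shift of $y$.
\end{lemma}

\begin{proof}
After a shift, $y$ is a complex of vector bundles $y^0\to\dots\to y^m$ with $m\ge1$ and not all terms zero. Let $K$ be the Koszul complex on $\mathbb P^m$, with terms
\[
K^{-l}=\textstyle\bigwedge^lH^0(\cO(1))\otimes\cO(-l).
\]
Let $K_i\subset K$ be the subcomplex of terms with $l\le i$. For $0\le i\le m$ it is quasi-isomorphic to $\Omega^i[i]$.

Consider the subcomplex $\cV=\bigoplus_iy^i\boxtimes K_i[-i]$ of $y\boxtimes K$. Its filtration by $i$ has graded pieces quasi-isomorphic to the bundles $y^i\boxtimes\Omega^i$, placed in degree zero. Hence $\cV$ is quasi-isomorphic to a nonzero vector bundle. It contains $\pi^*y=y\boxtimes K_0$ as a subcomplex. The terms of the quotient are sums of bundles $y^i\boxtimes\cO(-l)$ with $1\le l\le m$, and these are killed by $\pi_*$. Thus $\pi_*\cV\cong y$.
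\end{proof}

\begin{proposition}\label{prop:blowup}
Let $\cB$ be a factor of $D^b(W)$, and let $\cC=\langle\cB,\kk\rangle$. Then $\cC$ is a factor of $D^b(V)$ for a rational variety $V$ built from $W$.
\end{proposition}

\begin{proof}
The gluing $\cC$ is determined by the object $x=\iota^!j(\mathbb C)$ of $\cB$. Apply Lemma~\ref{lem:bundle} to the image $y$ of $x$ in $D^b(W)$, and put $W_1=W\times\mathbb P^m$. Choose a line bundle $L$ on $W_1$ such that $\cV\otimes L$ is globally generated. There is then a closed embedding
\[
e\colon W_1\hookrightarrow T=\mathrm{Grass}\times\mathbb P^N
\]
of codimension at least two with $e^*\cQ\cong\cV\otimes L$. Here $\mathrm{Grass}$ is a Grassmannian of positive dimension and $\cQ$ is the pullback of its universal quotient bundle. By Kapranov \cite{Kap}, the variety $T$ has a full exceptional collection and $\cQ$ is exceptional.

Let $\beta\colon V\to T$ be the blow-up along $W_1$, with exceptional divisor $i\colon D\to V$ and projection $q\colon D\to W_1$. By Orlov's blow-up formula \cite{Orl92}, the rational variety $V$ is built from $W$, and
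\[
\Psi\colon D^b(W)\to D^b(V),\qquad
\Psi(a)=i_*\bigl(q^*(\pi^*a\otimes L)\otimes\cO_D(D)\bigr),
\]
is fully faithful.

We have $q_*\cO_D(D)=0$, hence $\beta_*\Psi=0$. So there are no morphisms from the exceptional object $\beta^*\cQ$ to the image of $\Psi$. From $i^!=i^*\otimes\cO_D(D)[-1]$ we get
\[
\Psi^!(\beta^*\cQ)\cong\pi_*(e^*\cQ\otimes L^{-1})[-1]\cong\pi_*\cV[-1].
\]
A suitable shift $E$ of $\beta^*\cQ$ therefore satisfies $\Psi^!E\cong y$. The subcategory $\langle\Psi(\cB),E\rangle$ is the gluing determined by $x$, so it is equivalent to $\cC$.
\end{proof}

\section{Proofs of the main results}\label{sec:main}

\subsection{The classification of factors}

\begin{theorem}\label{thm:factors}
Let $\fS$ be a set of categories, not all zero, and let $\cA$ be a category. The following are equivalent:
\begin{enumerate}
\item $U(\cA)$ is a direct summand of a finite sum of motives of members of $\fS$.
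\item $\cA$ is a factor of a category $\langle\cS_1,\dots,\cS_r\rangle$ with all $\cS_i\in\fS$.
\end{enumerate}
If $\fS=\{D^b(Y):Y\in\fY\}$ for a set $\fY$ of varieties, they are also equivalent to:
\begin{enumerate}
\item[3.] $\cA$ is a factor of $D^b(V)$ for a variety $V$ built from $\fY$.
\end{enumerate}
In that case $V$ can be chosen rational.
\end{theorem}

\begin{proof}
Both (2) and (3) imply (1), by \eqref{eq:additive} and because $U(\kk)$ is a summand of each $U(Y)$. Condition (1) says that the identity of $U(\cA)$ lies in $I_\fS$. Hence it implies (2), by Theorem~\ref{thm:embedding} with $\cB=0$.

It remains to deduce (3) from (1). Let $Y$ be the blow-up of a large projective space along disjoint copies of the varieties occurring in (1). Then $Y$ is built from $\fY$, and $U(\cA)$ is a summand of $U(Y)$. Since $\dagger$ is bijective, there are morphisms
\[
v,w\colon U(\cA)\to U(Y)\qquad\text{with}\qquad w^\dagger v=1.
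\]
We now replace this pair by a single morphism $f$ with $f^\dagger f=1$.

Consider the graded quiver with vertices $1,2,3,4$, two arrows $1\to2$ and two arrows $3\to4$ of degree one, and one arrow $1\to4$ of degree zero. Its category of perfect modules has a full exceptional collection $E_1,\dots,E_4$ with
\[
\bigl(\chi(E_a,E_b)\bigr)_{a,b}=
\begin{pmatrix}1&-2&0&1\\0&1&0&0\\0&0&1&-2\\0&0&0&1\end{pmatrix}.
\]
Four applications of Proposition~\ref{prop:blowup}, starting from a point, embed this category in $D^b(T)$ for a variety $T$ with a full exceptional collection. The product $Y\times T$ is again built from $\fY$. Put $(v_1,v_2,v_3,v_4)=(w,w,v,v)$ and
\[
f=\sum_a[-\boxtimes E_a]\circ v_a\colon U(\cA)\to U(Y\times T).
\]
Then
\[
f^\dagger f=\sum_{a,b}\chi(E_a,E_b)\,v_a^\dagger v_b
=(2-2)\,w^\dagger w+(2-2)\,v^\dagger v+w^\dagger v=1.
\]
By Theorem~\ref{thm:embedding} for the set $\{\kk\}$, the category $\cA$ is a factor of some $\langle D^b(Y\times T),\kk,\dots,\kk\rangle$. We may assume that at least one copy of $\kk$ is present. Applying Proposition~\ref{prop:blowup} once for each copy, we embed this category in $D^b(V)$, where $V$ is rational and built from $Y\times T$. Hence $V$ is built from $\fY$.
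\end{proof}

\begin{remark}
Condition (2) uses no exceptional objects. Taking $\cA=\kk$, we find that a category glued from copies of one Calabi--Yau variety can contain an exceptional object. More generally, it can contain any prescribed exceptional collection and any prescribed phantom.
\end{remark}

\subsection{Curves and cubics}

For a curve $C$ we identify $J(C)=\Pic^0(C)$ with the subgroup of $K_0(C)$ of classes of rank and degree zero. Morphisms $U(X)\to U(Y)$ between motives of varieties are elements of $K_0(X\times Y)$.

\begin{lemma}\label{lem:curves}
Let $C,C'$ be curves.
\begin{enumerate}
\item The action on $\Pic^0$ defines a surjection $\Hom(U(C),U(C'))\to\Hom(J(C),J(C'))$ which is compatible with composition. Its kernel is $I_{\{\kk\}}$.
\item If $J(C)^m\cong J(C')^m$, then $U(C)^m\cong U(C')^m$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A class $\gamma\in K_0(C\times C')$ acts on $\Pic^0(C)$ by the homomorphism attached to the line bundle $\det\gamma$. Surjectivity follows from the classical decomposition
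\[
\Pic(C\times C')=\Pic(C)\times\Pic(C')\times\Hom(J(C),J(C')).
\]
The subgroup $I_{\{\kk\}}$ is generated by external products, and these act by zero. Conversely, if $\gamma$ acts by zero, then $\det\gamma=L\boxtimes L'$. After subtracting $[L\boxtimes L']$ and a multiple of $[\cO]$, we may assume that $\gamma$ has rank zero and trivial determinant. It is then a combination of classes of points, which are external products.

(2) Choose $x\in C$ and a line bundle $L$ with $\chi(L)=0$. The objects $\cO_C,\cO_x$ and the functors $a\mapsto a|_x$, $a\mapsto R\Gamma(a\otimes L)$ split off a summand $U(\kk)^2$. So $U(C)=U(\kk)^2\oplus M(C)$ in the idempotent completion of $\Mot$, and $\Hom(U(\kk),M(C))=\Pic^0(C)$.

This group is divisible, while the endomorphism ring of $U(\kk)$ is $\mathbb Z$. Hence every composite $U(\kk)\to M(C)\to U(\kk)$ vanishes. By (1), the functor $M(C)\mapsto J(C)$ is thus full, with kernel an ideal of square zero. Therefore isomorphisms lift along it.
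\end{proof}

\begin{proof}[Proof of Corollary~\ref{intro:curves}]
By Lemma~\ref{lem:curves}(1), the identity of $J(C')$ factors through a power of $J(C)$ if and only if the identity of $U(C')$ factors through a sum of copies of $U(C)$ and $U(\kk)$. Now apply Theorem~\ref{thm:factors}.

For the example let $\Lambda=\mathbb Z[\sqrt{-5}]$ and $\mathfrak a=(2,1+\sqrt{-5})$, and put $E=\mathbb C/\Lambda$ and $E'=\mathbb C/\mathfrak a$. The ideal $\mathfrak a$ is not principal, so $E\not\cong E'$. Complex elliptic curves are determined by their derived categories \cite[Chapter 5]{Huy}, so $D^b(E)\not\simeq D^b(E')$. On the other hand $\mathfrak a^2=(2)$, whence $\mathfrak a\oplus\mathfrak a\cong\Lambda\oplus\Lambda$ as $\Lambda$-modules. Thus $E'\times E'\cong E\times E$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{intro:cubics}]
(1) The hypothesis means that the diagonal is rationally equivalent to $X\times\{x\}$ plus a cycle whose support does not dominate the first factor \cite{Voi}. Rationally equivalent $n$-cycles give the same class in $K_0$ modulo sheaves with support of dimension less than $n$. Hence in $K_0(X\times X)$ we have
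\[
1=[\cO_\Delta]=\delta+\gamma,\qquad \delta=[\cO_X\boxtimes\cO_x],
\]
where $\gamma$ is a combination of sheaves whose supports do not dominate the first factor.

Resolving the projections of these supports and inducting on dimension, we can write $\gamma=(h\times\id)_*\gamma'$. Here $h\colon D\to X$ is a morphism from a disjoint union of varieties of dimension at most $n-1$. As a morphism of motives, $\gamma=\gamma'\circ h^*$. Transposing the kernels gives $1=\delta^t+h_*\circ\gamma'^t$. Composing the two expressions for $1$, we find
\[
1\equiv\gamma'\circ h^*h_*\circ\gamma'^t\pmod{I_{\{\kk\}}}.
\]
The kernel of $h^*h_*$ has class $(h\times h)^*[\cO_\Delta]$. Pullback between smooth quasi-projective varieties preserves the filtration of $K_0$ by codimension of support; see \cite[Expos\'e 0]{SGA6} and \cite[Example 15.1.5]{Ful}. So this class is a combination of sheaves on $D\times D$ with support of dimension at most $2(n-1)-n=n-2$.

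By resolution of singularities it is therefore a combination of classes $(a,b)_*[\cO_Z]$, where $Z$ is a variety of dimension at most $n-2$ and $a,b\colon Z\to D$. Such a class acts as $b_*a^*$, which factors through $U(Z)$. Hence $U(X)$ is a summand of a sum of motives of varieties of dimension at most $n-2$, and Theorem~\ref{thm:factors} applies.

(2) One direction follows from (1). Conversely, suppose that $\Ku(X)$ is a factor of the derived category of a variety built from curves. The complement of $\Ku(X)$ in $D^b(X)$ is generated by an exceptional collection, so $U(X)$ is a summand of some $\bigoplus_iU(C_i)$ with $C_i$ curves.

Morphisms of motives act on odd topological $K$-theory. The varieties $X$ and $C_i$ have torsion free cohomology with a single odd degree. Hence the Chern character identifies their odd $K$-groups with $H^3(X,\mathbb Z)$ and $H^1(C_i,\mathbb Z)$. By Riemann--Roch, the action respects Hodge structures up to Tate twist. Thus the intermediate Jacobian $J(X)$ is a direct factor of $\prod_iJ(C_i)$.

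The integral Hodge conjecture for one-cycles holds on products of Jacobians of curves \cite{BGF}, and it passes to direct factors. So the minimal class $\theta^4/4!$ of $J(X)$ is algebraic. By \cite[Theorem 1.7]{Voi}, this is equivalent to universal triviality of $\mathrm{CH}_0(X)$.

(3) These fourfolds have universally trivial $\mathrm{CH}_0$ by \cite[Theorem 5.6]{Voi}. The motive of a curve $C$ is a summand of $U(C\times\mathbb P^1)$. The claim therefore follows from (1) and Theorem~\ref{thm:factors}.
\end{proof}

\subsection{The Jordan--H\"older invariants}

Recall from \cite[Chapter VII]{Bass} that $K_1(\Mot)$ is the colimit of the abelianizations of the groups $\Aut(M)$ under the maps $u\mapsto u\oplus1$. We write it additively. The class $[u]$ is additive for composition and for direct sums, and it is invariant under conjugation by isomorphisms. The rule $[u]\mapsto[u^\dagger]$ is an endomorphism of $K_1(\Mot)$.

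A \emph{transvection} of $M$ is an automorphism $1-zw$, where $z\colon M'\to M$ and $w\colon M\to M'$ satisfy $wz=0$. Unitriangular $2\times2$ block matrices are examples. By Whitehead's lemma they have class zero. By the same lemma, if $[u]=0$ then some $u\oplus1$ is a product of transvections.

\begin{definition}\label{def:disc}
The \emph{discriminant} of an isomorphism $g\colon U(\cA)\to U(\cB)$ is
\[
\disc(g)=[g^\dagger g]\in K_1(\Mot).
\]
We write $\cA\approx\cB$ if for some category $\cR$ there is an isomorphism $U(\cA\times\cR)\to U(\cB\times\cR)$ of discriminant zero.
\end{definition}

The discriminant is additive for direct sums. It is also additive for composition, because $(hg)^\dagger hg=(g^\dagger g)\,g^{-1}(h^\dagger h)g$.

The next lemma changes the Euler form by a transvection without changing the class in $\Gr$. We glue on one copy of a category and then remove a different copy.

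\begin{lemma}\label{lem:transvection}
Let $t$ be a transvection of $U(\cB)$. Then there are a category $\cB'$ with $[\cB']=[\cB]$ in $\Gr$ and an isomorphism $h\colon U(\cB)\to U(\cB')$ with $h^\dagger h=t$.
\end{lemma}

\begin{proof}
Write $t=1-zw$ with $z\colon U(\cS)\to U(\cB)$ and $wz=0$. Choose $v\colon U(\cS)\to U(\cB)$ with $v^\dagger=w$. Form a gluing $\cC=\langle\cB,\cS\rangle$ for which $\iota^!j$ has class $z-v$. We denote the classes of $\iota$ and $j$ by the same letters, and put $f=\iota v+j$. By \eqref{eq:additive},
\[
\iota^\dagger f=z,\qquad f^\dagger\iota=w,\qquad
f^\dagger f=wv+w(z-v)+1=1.
\]
By Corollary~\ref{cor:isometry}, the class $f$ is realized by an embedding of $\cS$ in a category $\cC'=\langle\cC,\cP\rangle$ with $U(\cP)=0$. The inclusion identifies $U(\cC)$ with $U(\cC')$, compatibly with $\dagger$. Let $\cB'$ be the right orthogonal of this new copy of $\cS$. Then in $\Gr$,
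\[
[\cB']+[\cS]=[\cC']=[\cB]+[\cS].
\]

Let $\lambda\colon U(\cC')\to U(\cB')$ be the class of the left adjoint to the inclusion of $\cB'$. The projection triangle of $\cC'=\langle\cB',\cS\rangle$ shows that $\lambda$ is a cokernel of $f$ and that $\lambda^\dagger\lambda=1-ff^\dagger$. Since $(\iota,f)\colon U(\cB)\oplus U(\cS)\to U(\cC')$ is invertible, so is $h=\lambda\iota$. Finally,
\[
h^\dagger h=\iota^\dagger(1-ff^\dagger)\iota=1-zw.\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:JH}
\begin{enumerate}
\item We have $[\cA]=[\cB]$ in $\Gr$ if and only if $\cA\approx\cB$.
\item The rule $[\cA]\mapsto([U(\cA)],[\Se_\cA])$ defines a homomorphism $\Gr\to K_0(\Mot)\oplus K_1(\Mot)$ whose kernel is annihilated by $2$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) The relation $\approx$ is an equivalence relation compatible with products. Its classes form a cancellative commutative monoid, which embeds in its group completion. By \eqref{eq:additive} we have $\langle\cB,\cS\rangle\approx\cB\times\cS$, and every phantom satisfies $\cP\approx0$. So the map to the group completion factors through $\Gr$. Hence $[\cA]=[\cB]$ implies $\cA\approx\cB$.

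Conversely, let $\cA\approx\cB$. We may take the product of both with the same category. We can therefore assume that there is an isomorphism $g\colon U(\cA)\to U(\cB)$ such that $g^\dagger g=t_1\cdots t_m$ is a product of transvections. If $m>0$, apply Lemma~\ref{lem:transvection} to the transvection $t=gt_m^{-1}g^{-1}$ of $U(\cB)$. We get $[\cB']=[\cB]$ and an isomorphism $hg\colon U(\cA)\to U(\cB')$ with
\[
(hg)^\dagger hg=g^\dagger tg=t_1\cdots t_{m-1}.
\]
By induction we reduce to the case $g^\dagger g=1$, which is Corollary~\ref{cor:isometry}.

(2) Let $g\colon U(\cA)\to U(\cB)$ be any isomorphism. By \eqref{eq:serre} we have $g^{\dagger\dagger}=\Se_\cB\,g\,\Se_\cA^{-1}$. Hence
\begin{equation}\label{eq:discserre}
[(g^\dagger g)^\dagger]=[g^\dagger g^{\dagger\dagger}]=\disc(g)+[\Se_\cB]-[\Se_\cA].
\end{equation}
If $\disc(g)=0$, then the left side vanishes as well, and so $[\Se_\cA]=[\Se_\cB]$. The class of the Serre functor is additive for products. Together with (1), this shows that the homomorphism is well defined.

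Every element of $\Gr$ has the form $[\cA]-[\cB]$. Suppose that it lies in the kernel. After taking the product of $\cA$ and $\cB$ with the same category, there is an isomorphism $g\colon U(\cA)\to U(\cB)$. Then $g'=(g^\dagger)^{-1}$ is a second such isomorphism, and $g'^\dagger g'=(g^\dagger g^{\dagger\dagger})^{-1}$. Since $[\Se_\cA]=[\Se_\cB]$, formula \eqref{eq:discserre} gives $\disc(g')=-\disc(g)$. Thus $g\oplus g'$ has discriminant zero, and $2[\cA]=2[\cB]$ by (1).
\end{proof}

\begin{corollary}
Let $X,Y$ be varieties of the same dimension with trivial canonical bundles. If $U(X)^m\cong U(Y)^m$, then $2m[D^b(X)]=2m[D^b(Y)]$ in $\Gr$. In particular, $4[D^b(E)]=4[D^b(E')]$ for the elliptic curves in the proof of Corollary~\ref{intro:curves}.
\end{corollary}

\begin{proof}
The Serre functors act on the isomorphic motives $U(X)^m$ and $U(Y)^m$ by the same sign, so they have the same class in $K_1(\Mot)$. Now apply Theorem~\ref{thm:JH}(2). For the last claim, $E^2\cong E'^2$ gives $U(E)^2\cong U(E')^2$ by Lemma~\ref{lem:curves}(2).
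\end{proof}

\end{document}
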